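\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Polynomial Bounds in Suslin's Stability Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an infinite field and let $m\ge 3$. We prove that a matrix
of degree $d$ in $\SL_m(k[x_1,\dots,x_n])$ is a product of elementary
matrices whose number and degrees are bounded by polynomials in $m$
and $d$, independently of $n$. For fixed $m$ and $n$ the number of
factors is $O(d)$, and this order is optimal over $\mathbb{C}$. The
proof combines Suslin's patching argument with the Brian\c{c}on--Skoda
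theorem. The same method shows that the image of an idempotent
polynomial matrix has a basis of polynomially bounded degree, where
earlier bounds were exponential in $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R=k[x_1,\dots,x_n]$, where $k$ is an infinite field. For $i\ne j$
and $c\in R$, the \emph{elementary matrix} $e_{ij}(c)$ is obtained from
the identity by putting $c$ in position $(i,j)$. Suslin's stability
theorem \cite{s} says that elementary matrices generate $\SL_m(R)$
whenever $m\ge3$. We are concerned with the size of the resulting
factorizations, which we measure as follows.

\begin{definition}
The \emph{degree} of a matrix over $R$ is the largest total degree of
an entry. A factorization
$A=e_{i_1j_1}(c_1)\cdots e_{i_Nj_N}(c_N)$ has \emph{length} $N$ and
\emph{degree} $\max_l\deg c_l$.
\end{definition}

When $n=1$, the Euclidean algorithm controls both quantities. With
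more variables it is no longer available, and the hypothesis $m\ge3$
becomes necessary.

\begin{example}
\label{cohn}
Cohn \cite{co} showed that
\[
C=\begin{bmatrix}1+xy&x^2\\-y^2&1-xy\end{bmatrix}\in\SL_2(k[x,y])
\]
is not a product of elementary matrices. However, in $\SL_3(k[x,y])$
we have
\[
C\oplus1=e_{13}(x)e_{23}(-y)e_{31}(y)e_{32}(x)
e_{13}(-x)e_{23}(y)e_{31}(-y)e_{32}(-x).
\]
\end{example}

Park and Woodburn \cite{pw} turned Suslin's proof into an algorithm
based on Gr\"obner bases, without bounding the size of its output. In
the other direction, van der Kallen \cite{vdk} proved that the length
is unbounded already on $\SL_3(\mathbb{C}[x])$, so any bound must
involve the degree $d$ of the matrix.

More is known about the closely related Quillen--Suslin theorem. Its
effective versions give bases of degree $(md)^{O(n)}$ for kernels of
unimodular matrices \cite{fg,cc} and for images of idempotent matrices
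\cite{abds}. They rest on the effective Nullstellensatz, whose degree
bound $d^n$ cannot be improved \cite{k}. The proof of the stability
theorem also uses partitions of unity in $R$, so one might expect an
exponential bound there too. We know of no published bound for it that
avoids this growth. Thus the effective form of Suslin's theorem comes
down to the question:\ \emph{Can the length and the degree be kept
polynomial?}

The answer is yes, and the bounds need not involve $n$ at all.
Throughout the paper $d\ge1$, the constants implied by $O(\cdot)$ are
absolute, and
\[
\nu=\min\{n,2m^2d\}+1.
\]

\begin{theorem}
\label{main}
If $m\ge3$ and $A\in\SL_m(R)$ has degree at most $d$, then $A$ has a
factorization into elementary matrices of length $O(\nu m^5d)$ and
degree $O(\nu m^7d^4)$. In particular, in any number of variables there
is one of length $O(m^7d^2)$ and degree $O(m^9d^5)$.
\end{theorem}

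Section 2 contains the proof. In Section 3 we replace the bound
$(md)^{O(n)}$ for idempotent matrices by a polynomial one. In Section 4
we show that, for fixed $m$ and $n$, the linear bound on the length has
the right order.

\section{Proof of the Main Theorem}

We will join $A$ to a constant matrix by a one-parameter family, factor
the family locally on $\mathbb{A}^n$, and patch. We first construct the
partitions of unity used for patching. The following form of the
Brian\c{c}on--Skoda theorem is due to Lipman and Sathaye \cite{ls}; see
also \cite[Ch.\ 13]{hs}.

\begin{theorem}
\label{bs}
If an ideal $J$ in a polynomial ring over a field is generated by $\mu$
elements, then the integral closure of $J^\mu$ is contained in $J$.
\end{theorem}

All valuations will be real valued and trivial on $k$. Given a
valuation $v$ of $k(x)=k(x_1,\dots,x_n)$, put
\[
|v|=\max\{0,-v(x_1),\dots,-v(x_n)\}.
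\]
If $\tau$ is a finite set of new indeterminates, we give $k(x,\tau)$ the
Gauss extension of $v$: the value of a polynomial in $\tau$ is the least
value of its coefficients. The residues of the elements of $\tau$ are
then algebraically independent over the residue field of $k(x)$.
Nonzero elements of $k[\tau]$ have value $0$, and
$v(u)\ge-|v|\deg_xu$ for $0\ne u\in R[\tau]$. A \emph{specialization}
of $u$ is obtained by giving $\tau$ values in $k$.

The next lemma turns an estimate at infinity into a degree bound. This
use of Skoda's theorem goes back to Brownawell \cite{b}; see also
\cite{el,hi}.

\begin{lemma}
\label{partition}
Let $Q\in R[\tau]$ have $\deg_xQ\le\Delta$, and assume that its
coefficients generate a field of transcendence degree less than $\nu$
over $k$. Assume that there is an integer $L\ge0$ with $v(Q)\le L|v|$
for every valuation $v$ of $k(x)$. Then $Q$ has nonzero specializations
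$r_1,\dots,r_\mu$, with $\mu\le\nu$, such that for every $N\ge1$ there
are $y_0,\dots,y_\mu\in R$ satisfying
\[
y_0=0,\qquad y_\mu=1,\qquad y_j\equiv y_{j-1}\bmod r_j^N,\qquad
\deg y_j\le\nu N(\Delta+L).
\]
\end{lemma}

\begin{proof}
Write $x_i=X_i/X_0$ and $S=k[X_0,\dots,X_n]$. If $\deg u\le\Delta$, set
$\hat u=X_0^\Delta u\in S_\Delta$. Since $k$ is infinite, the
specializations and the coefficients of $Q$ have the same $k$-span. Let
$W\subseteq S_\Delta$ be the image of this span. The graded domain
$k[W]$ has dimension $\mu\le\nu$.

A prime of $k[W]$ not containing $W$ contains $\hat r$ only for a
proper Zariski closed set of specializations $r$. Hence we can choose
$r_1,\dots,r_\mu$ successively so that $\hat r_1,\dots,\hat r_\mu$ is a
homogeneous system of parameters of $k[W]$. Then
$W^{l+1}=\sum_j\hat r_jW^l$ for $l\gg0$.

Let $v$ be a discrete valuation of the fraction field of $S$ which is
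nonnegative on $S$. Its restriction to $k(x)$ has $|v|\le v(X_0)$, so
\[
\min_jv(\hat r_j)=\min_{w\in W}v(w)=\Delta\, v(X_0)+v(Q)
\le(\Delta+L)\,v(X_0).
\]
By the valuative criterion, $X_0^{N(\Delta+L)}$ is integral over
$J=\langle\hat r_1^N,\dots,\hat r_\mu^N\rangle$. Theorem~\ref{bs} gives
$X_0^{\mu N(\Delta+L)}\in J$. Dehomogenizing a homogeneous expression
for this element, we get $1=\sum_jc_jr_j^N$, where each term has degree
at most $\mu N(\Delta+L)$. Take the $y_j$ to be the partial sums.
\end{proof}

To check the hypothesis on $v(Q)$, we use the fact that a curve misses
a generic subvariety of codimension two. Here is a version of this for
valuations.

\begin{lemma}
\label{avoid}
Let $K\subseteq\Omega$ be valued fields and let $\sigma\in\Omega$. Let
$Z$ be an $m\times j$ matrix over the valuation ring of $\Omega$ whose
entries have algebraically independent residues over the residue field
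of $K$. Let $B$ be a $(j+1)\times m$ matrix over the valuation ring of
$K(\sigma)$ whose reduction $\bar B$ has rank $j+1$. Then
$\bar B\bar Z$ has rank $j$.
\end{lemma}

\begin{proof}
We may assume $j\ge1$. The residue field $\kappa$ of $K(\sigma)$ has
transcendence degree at most one over that of $K$. So the entries of
$\bar Z$ generate a field of transcendence degree at least $mj-1$ over
$\kappa$. The $(j+1)\times j$ matrices of rank less than $j$ form a
variety of codimension two. Its inverse image under the surjective
linear map $Y\mapsto\bar BY$ has codimension two and is defined over
$\kappa$. Hence it cannot contain $\bar Z$.
\end{proof}

We now introduce the one-parameter family. Put $\delta=md$, and let $M$
be any $m\times m$ matrix over $R$ of degree at most $d$. Choose
$\xi\in k^n$ at which the leading form of every nonzero minor of $M$ is
nonzero, and set
\begin{equation}
\label{family}
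h(s)=(1-s)(x+s\xi),\qquad H(s)=M(h(s)).
\end{equation}
Thus $H(0)=M$, while $H(1)=M(0)$ has entries in $k$. If $u\in R$ has
degree at most $l$, then $u(h(s))$ has degree at most $l$ in $x$ and
total degree at most $2l$ in $x,s$. The coefficient of $s^{2l}$ is the
constant $(-1)^lu_l(\xi)$, where $u_l$ is the degree $l$ part of $u$.
In particular, at most $2m^2d$ of the coefficients of the entries of
$H(s)$ are nonconstant. Therefore
\begin{equation}
\label{trdeg}
\mathrm{trdeg}_k\,k(\text{coefficients of the entries of }H(s))<\nu.
\end{equation}

Let $g,g'$ be $m\times m$ matrices of indeterminates and let $G=g'Hg$.
For $1\le i<m$, let $a_i$ be the leading $i\times i$ minor of $G$, and
let $b_i$ be the minor with rows $1,\dots,i$ and columns
$1,\dots,i-1,i+1$. Suppose that the largest degree $d_i$ of an
$i\times i$ minor of $M$ is positive. By the Cauchy--Binet formula,
$a_i$ and $b_i$ have degree at most $\delta$ in $x$ and total degree at
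most $2d_i\le2\delta$ in $x,s$. Their coefficients of $s^{2d_i}$ lie in
$k[g,g']$, and they are nonzero, as one sees by specializing $g,g'$ to
permutation matrices. All resultants below are taken with respect to
$s$.

\begin{lemma}
\label{resultant}
Let $v$ be a valuation of $k(x)$, extended to an algebraic closure
$\Omega$ of $k(x,g,g')$ through the Gauss extension. Let $F$ consist of
the first $i$ rows of $g'H$. Then
\[
v(\Res(a_i,b_i))=\sum_\sigma v(b_i(\sigma)),
\]
where $\sigma$ runs over the $2d_i$ roots of $a_i$, counted with
multiplicity. For each root $\sigma$:
\begin{enumerate}
\item The entries of $H(\sigma)$ have value at least $-2d|v|$.
\item If $F(\sigma)$ has rank $i$, then $v(b_i(\sigma))$ is the least
value of a maximal minor of $F(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leading coefficient of $a_i$ has value $0$, which gives the formula
for the resultant. The coefficient of $s^{2d_i-l}$ has value at least
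$-l|v|$. Hence $v(\sigma)\ge-|v|$, the coordinates of $h(\sigma)$ have
value at least $-2|v|$, and (1) follows.

For (2), let $K=k(x,g')$ and let $g_1,\dots,g_m$ be the columns of $g$.
Write $F(\sigma)=\Gamma B$, where $\Gamma$ is an $i\times i$ submatrix
whose determinant has the least value. By Cramer's rule $B$ has entries
in the valuation ring of $K(\sigma)$, and it contains an identity
matrix. Lemma~\ref{avoid} shows that
$\bar B\bar g_1,\dots,\bar B\bar g_{i-1}$ are linearly independent.
Since $\bar B$ is surjective, the linear form
\[
w\longmapsto\det(\bar B\bar g_1,\dots,\bar B\bar g_{i-1},\bar Bw)
\]
is nonzero. Now $\sigma$ is algebraic over $K(g_1,\dots,g_i)$, so the
entries of $\bar g_{i+1}$ are algebraically independent over the
residue field of $K(g_1,\dots,g_i,\sigma)$. This field contains the
coefficients of the form, which therefore does not vanish at
$\bar g_{i+1}$. Thus $v(b_i(\sigma))=v(\det\Gamma)$.
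\end{proof}

Next we need a way to keep track of denominators. Fix $0\ne r\in R$ and
an integer $\Delta\ge\max\{\deg r,4\delta^2\}$. Write $R_r=R[1/r]$, and
define
\[
\cF_t=\{u/r^t\mid u\in R[s],\ \deg_xu\le2t\Delta,\
\deg_su\le2t\delta\}\subseteq R_r[s].
\]
These are increasing $k$-subspaces with
$\cF_t\cF_{t'}\subseteq\cF_{t+t'}$. Each is stable under substituting
an element of $k$ for $s$, and under exact division by a monic
polynomial in $k[s]$. If $D\in R$ divides $r$, then
\begin{equation}
\label{small}
u/D\in\cF_1\quad\text{whenever}\quad
\deg_xu\le\Delta\ \text{and}\ \deg_su\le2\delta.
\end{equation}

\begin{definition}
A factorization $F_1\cdots F_N$ in $\GL_m(R_r[s])$ has \emph{type}
$(\ell,t)$ if at most $\ell$ of the factors involve $s$, those factors
are elementary, and all the matrices $F_j$, $F_1\cdots F_j$ and
$(F_1\cdots F_j)^{-1}$ have entries in $\cF_t$.
\end{definition}

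Concatenating factorizations of types $(\ell,t)$ and $(\ell',t')$ gives
one of type $(\ell+\ell',t+t')$. Transposing one of type $(\ell,t)$
gives one of type $(\ell,2t)$. Adding an identity block or permuting
the coordinates does not change the type.

The following is Suslin's patching argument (see \cite{s} or
\cite[Ch.\ VI]{la}), with the degrees recorded.

\begin{lemma}
\label{patch}
Let $m\ge3$, and suppose that $H\in\SL_m(R[s])$ has a factorization of
type $(\ell,t)$. Let $y,y'\in R$ have degree at most $Y$, with
$y\equiv y'\bmod r^{5t}$. Then $H(y')H(y)^{-1}$ is a product of at most
$2m^3\ell$ elementary matrices over $R$ of degree at most
$10t(\Delta+\delta Y)$.
\end{lemma}

\begin{proof}
Let $P_j=F_1\cdots F_j$ and $W_j=P_j(y')P_j(y)^{-1}$. If $F_j$ does not
involve $s$, then $W_j=W_{j-1}$. If $F_j=e_{\alpha\beta}(c)$, then
\[
W_j=W_{j-1}\cdot P_{j-1}(y)\,e_{\alpha\beta}(\gamma)\,P_{j-1}(y)^{-1}
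=W_{j-1}(I+\gamma uw).
\]
Here $\gamma=c(y')-c(y)$, $u$ is column $\alpha$ of $P_{j-1}(y)$, and
$w$ is row $\beta$ of its inverse. Let $w'$ be row $\alpha$ of the
inverse, and let $\varepsilon_1,\dots,\varepsilon_m$ be the standard
columns. From $wu=0$ and $w'u=1$ we get
\[
w=\sum_{i<l}(w_iw'_l-w_lw'_i)(u_l\varepsilon_i^T-u_i\varepsilon_l^T).
\]
Every summand kills $u$. Hence $I+\gamma uw$ is the product of the
$\binom m2$ matrices $I+\tilde u\tilde w$, where
\[
\tilde u=r^tu,\qquad
\tilde w=\frac{r^t\gamma}{r^{5t}}\cdot r^{2t}(w_iw'_l-w_lw'_i)\cdot
(\tilde u_l\varepsilon_i^T-\tilde u_i\varepsilon_l^T).
\]
The entries of $r^tu$, $r^tw$, $r^tw'$ and the element $r^t\gamma$ lie
in $R$ and have degree at most $D=2t(\Delta+\delta Y)$. Moreover
$y'-y$ divides $r^t\gamma$. So $\tilde u$ and $\tilde w$ have entries
in $R$, of degrees at most $D$ and $4D$.

Since $m\ge3$, there is an index $p\ne i,l$. Put
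$U=(\tilde u-\tilde u_p\varepsilon_p)\varepsilon_p^T$ and
$V=\varepsilon_p\tilde w$. Then $U^2=V^2=VU=0$, which gives
\[
I+\tilde u\tilde w=(I+\tilde u_pV)(I+U)(I+V)(I-U)(I-V).
\]
This is a product of $2m+4$ elementary matrices of degree at most $5D$.
Finally, $\binom m2(2m+4)\le2m^3$.
\end{proof}

The last ingredient is a local factorization of $2\times2$ matrices.
Let $a,b\in R[s]$ have degree at most $\delta$ in $x$ and at most $e$
in $s$, where $1\le e\le2\delta$. Given $\lambda_1,\dots,\lambda_{2e}$,
set
\begin{equation}
\label{dj}
\begin{gathered}
(\phi_1,\dots,\phi_{2e})=(a,b,sa,sb,\dots,s^{e-1}a,s^{e-1}b),\\
D_j=\det\big(\phi_i(\lambda_l)\big)_{1\le i,l\le j},\qquad D_0=1.
\end{gathered}
\end{equation}
The coefficient matrix of the $\phi_i$ is the Sylvester matrix of $a$
and $b$. So $D_{2e}$ is, up to sign, the Sylvester determinant
$\Res(a,b)$ times the Vandermonde determinant of the $\lambda_l$. All
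minors of the Sylvester matrix and of $(\phi_i(\lambda_l))$ have degree
at most $2e\delta\le4\delta^2$ in $x$.

\begin{lemma}
\label{twobytwo}
Suppose that $\lambda_1,\dots,\lambda_{2e}\in k$ are distinct and that
each $D_j$ divides $r$. Then there is a matrix
\[
T=\begin{bmatrix}a&b\\p&q\end{bmatrix}\in\SL_2(R_r[s]),
\qquad p,q\in\cF_1,
\]
such that $T\oplus1$ has a factorization of type $(14e,O(1))$.
\end{lemma}

\begin{proof}
Since $\Res(a,b)$ divides $r$, Cramer's rule and \eqref{small} give
$p,q\in\cF_1$ with $aq-bp=1$. We will lower the degree of the first row
by means of Thiele's interpolating continued fraction for $b/a$.

Let $z_j=s-\lambda_j$ and $\pi_j=z_1\cdots z_{j-1}$. Starting with
$V_1=I$, we construct matrices $V_1,\dots,V_{2e}$ over $R_r[s]$ such
that
\[
T_j=\diag(\pi_j^{-1},1)\,TV_j\in\SL_2(R_r[s]).
\]
Write $(f_j,f_j^*)$ for the first row of $T_j$. We show below that
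$f_j(\lambda_j)$ is a unit of $R_r$. Granting this for the current
value of $j$, put
\[
\alpha_j=-f_j^*(\lambda_j)/f_j(\lambda_j),\qquad
V_{j+1}=V_j\begin{bmatrix}\alpha_j&-z_j\\1&0\end{bmatrix}.
\]
Then $\det V_{j+1}=\pi_{j+1}$, and the first row
$\pi_j(\alpha_jf_j+f_j^*,-z_jf_j)$ of $TV_{j+1}$ is divisible by
$\pi_{j+1}$, as required.

Order the vectors
$\varepsilon_1,\varepsilon_2,s\varepsilon_1,s\varepsilon_2,\dots$ as
listed. By induction, the two columns of $V_j$ are, up to sign, the
$j$th and $(j+1)$st of these vectors plus $R_r$-linear combinations of
earlier ones. Thus
\[
\pi_jf_j=\pm\phi_j+\sum_{i<j}c_i\phi_i,
\]
where the $c_i\in R_r$ are the remaining coefficients of the first
column of $V_j$. This polynomial vanishes at
$\lambda_1,\dots,\lambda_{j-1}$. By Cramer's rule, each $c_i$ is, up to
sign, a minor of $(\phi_i(\lambda_l))$ divided by $D_{j-1}$. A row
operation in $D_j$ also gives
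\[
\pi_j(\lambda_j)f_j(\lambda_j)=\pm D_j/D_{j-1}.
\]
So $f_j(\lambda_j)$ is a unit, and the construction continues.

By \eqref{small}, $f_j(\lambda_j)^{\pm1}$ and the first column of $V_j$
lie in $\cF_1$. The same holds for the second column, which for $j>1$
is $-z_{j-1}$ times the first column of $V_{j-1}$ and has degree at
most $e$ in $s$. Hence $T_j$ has entries in $\cF_2$ and
$\alpha_j\in\cF_3$. Note that these bounds do not depend on $j$.

To pass from $T_j$ to $T_{j+1}$ we use an instance of the
multiplicativity of Mennicke symbols \cite{bms}. Suppose that
\[
S=\begin{bmatrix}1+z\alpha&z\beta\\ \gamma&\zeta\end{bmatrix}
\quad\text{and}\quad
S'=\begin{bmatrix}1+z\alpha&\beta\\ z\gamma&\zeta\end{bmatrix}
\]
have determinant $1$, and let $\Pi$ be the $3\times3$ permutation
matrix exchanging the last two coordinates. Performing the column
operations in order, one finds that
\begin{equation}
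\label{mennicke}
\begin{aligned}
\Pi(S\oplus1)\Pi=(S'\oplus1)\,&e_{31}(\gamma)\,
e_{32}(\beta\gamma-\alpha\zeta)\,e_{23}(z)\,e_{12}(-\beta)\\
&\cdot e_{32}(\alpha)\,e_{21}(-z\gamma)\,e_{23}(-z\zeta).
\end{aligned}
\end{equation}
Apply this with $z=z_j$ and
$S=T_j\,e_{12}(\alpha_j)\,\diag(f_j(\lambda_j)^{-1},f_j(\lambda_j))$.
Since $S'=\diag(z^{-1},1)\,S\,\diag(z,1)$, we have
\[
T_{j+1}=S'\,\diag(f_j(\lambda_j),f_j(\lambda_j)^{-1})
\begin{bmatrix}0&-1\\1&0\end{bmatrix}.
\]
It follows that $T_j\oplus1=\Pi(T_{j+1}\oplus1)E_j$, where $E_j$ is a
product of seven elementary matrices and two matrices of determinant
$\pm1$ not involving $s$. All nine have entries in $\cF_{O(1)}$.
Therefore
\begin{equation}
\label{tfact}
T\oplus1=\Pi^{2e-1}(T_{2e}\oplus1)E_{2e-1}\cdots E_1.
\end{equation}

The degree of $\pi_{2e}f_{2e}$ in $s$ is at most $2e-1=\deg\pi_{2e}$,
so $f_{2e}$ equals the unit $f_{2e}(\lambda_{2e})$. Thus $T_{2e}$ is the
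product of a lower elementary matrix, $\diag(f_{2e},f_{2e}^{-1})$ and
an upper elementary matrix, with entries in $\cF_3$. After this
substitution, at most $7(2e-1)+2\le14e$ factors of \eqref{tfact}
involve $s$. The partial product ending with $E_j$ is
$\Pi^{j-1}(T_j\oplus1)$, and every partial product differs from one of
these, or from $I$, by at most nine factors. All have determinant
$\pm1$. Hence they and their inverses have entries in $\cF_{O(1)}$.
\end{proof}

We are ready to put these lemmas together.

\begin{proof}[Proof of Theorem \ref{main}]
A matrix in $\SL_m(k)$ is a product of $O(m^2)$ elementary matrices
over $k$, so assume that $A$ is not constant. Then $d_i>0$ for
$1\le i<m$. Indeed, if $\wedge^iA$ were constant, then $A(0)^{-1}A$
would preserve every $i$-dimensional subspace of $k(x)^m$. It would
then be a scalar matrix of determinant $1$, hence constant.

Form $H$, $G$, $a_i$ and $b_i$ from $M=A$. Let $b_i^*$ be the minor of
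$G$ with rows $1,\dots,i-1,i+1$ and columns $1,\dots,i$. Take new
indeterminates $\lambda_1,\dots,\lambda_{4\delta}$, and form the
determinants \eqref{dj}, with $e=2d_i$, for each of the pairs
$(a_i,b_i)$ and $(a_i,b_i^*)$. There are at most $8m\delta$ such
determinants. Let $Q\in R[g,g',\lambda]$ be their product, multiplied
by
\[
\det g\cdot\det g'\cdot\prod_{l<l'}(\lambda_l-\lambda_{l'}).
\]
Then $\deg_xQ\le\Delta=32m\delta^3$.
\medskip

We first estimate $v(Q)$. Let $\sigma$ be a root of $a_i$. The
determinant of $g'H(\sigma)$ is $\det g'$, which has value $0$. Expand
it along the first $i$ rows. By Lemma~\ref{resultant}(1), the
complementary minors have value at least $-2\delta|v|$, so some maximal
minor of $F(\sigma)$ has value at most $2\delta|v|$. The rest of
Lemma~\ref{resultant} now gives
\[
v(\Res(a_i,b_i))\le4\delta^2|v|.
\]
By the Cauchy--Binet formula, $D_j$ is the sum of the maximal minors of
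the first $j$ rows of the Sylvester matrix, each multiplied by a
generalized Vandermonde determinant in $\lambda_1,\dots,\lambda_j$.
These Vandermonde determinants have coefficients $\pm1$, and no two
share a monomial. Hence $v(D_j)$ is the least value of those minors.
Expanding the Sylvester determinant along its first $j$ rows, we obtain
\[
v(D_j)\le v(\Res(a_i,b_i))+4\delta^2|v|\le8\delta^2|v|.
\]
The same argument for the transpose of $A$ treats the pairs
$(a_i,b_i^*)$. Thus
\begin{equation}
\label{vq}
v(Q)\le2\Delta|v|.
\end{equation}
\medskip

Next let $r$ be a nonzero specialization of $Q$, and specialize $g$,
$g'$, $\lambda$ and $G$ accordingly. We claim that
\begin{equation}
\label{local}
H\ \text{has a factorization of type}\ (O(m^2d),O(m)).
\end{equation}
To prove this, we construct matrices $M_j\in\GL_j(R_r[s])$ for
$j=m,\dots,1$, starting with $M_m=G$. Each $M_j$ will have entries in
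$\cF_2$, and will agree with the leading $j\times j$ block of $G$
either outside its last row or outside its last column. Expanding along
that row or column shows that all minors of $M_j$ then lie in $\cF_3$.
We have $\det M_m\in k^*$, and we will have $\det M_j=1$ for $j<m$.

Suppose that $j\ge2$ and that $M_j$ agrees with $G$ outside its last
row. Let $T$, $p$, $q$ be given by Lemma~\ref{twobytwo} for the pair
$(a_{j-1},b_{j-1})$. Define $M_{j-1}$ to be the leading block of size
$j-1$ in $M_j(I_{j-2}\oplus T)^{-1}$. Its first $j-2$ columns agree with
$G$, and its last column has entries $qG_{l,j-1}-pG_{l,j}\in\cF_2$. Its
determinant is $qa_{j-1}-pb_{j-1}=1$. Block elimination gives
\[
M_j=\begin{bmatrix}I&0\\w&1\end{bmatrix}
\begin{bmatrix}M_{j-1}&0\\0&\det M_j\end{bmatrix}
\begin{bmatrix}I&u\\0&1\end{bmatrix}(I_{j-2}\oplus T).
\]
Here $u$ and $w$ have entries in $\cF_{O(1)}$, because $M_{j-1}^{-1}$
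has entries in $\cF_3$. If instead $M_j$ agrees with $G$ outside its
last column, we apply the same step to the transpose, using the pair
$(a_{j-1},b_{j-1}^*)$.

Since $M_1=1$, this expresses $H=(g')^{-1}Gg^{-1}$ as a product of
$O(m)$ matrices of three kinds. Those in $\GL_m(k)$ have type $(0,0)$.
The triangular ones are products of fewer than $m$ elementary matrices
from a single row or column, which is a factorization of type
$(m,O(1))$. The others are copies of some $T$ or its transpose in two
of the coordinates. As $m\ge3$, Lemma~\ref{twobytwo} gives these
factorizations of type $(28\delta,O(1))$. Concatenating, we get
\eqref{local}.
\medskip

Fix $\ell=O(m^2d)$ and $t=O(m)$ as in \eqref{local}, independently of
$r$. By \eqref{trdeg} and \eqref{vq}, Lemma~\ref{partition} applies to
$Q$. With $N=5t$, it gives $r_1,\dots,r_\mu$ and $y_0,\dots,y_\mu$,
where
\[
\deg y_j\le Y=15\nu t\Delta=O(\nu m^5d^3).
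\]
Since $H(y_0)=A$ and $H(y_\mu)=A(0)$, we have
\[
A=\big(H(y_0)H(y_1)^{-1}\big)\cdots
\big(H(y_{\mu-1})H(y_\mu)^{-1}\big)\,A(0).
\]
Apply Lemma~\ref{patch}, with $r=r_j$, to the $j$th factor. The
resulting factorization of $A$ has length at most
$2\nu m^3\ell+O(m^2)=O(\nu m^5d)$ and degree at most
$10t(\Delta+\delta Y)=O(\nu m^7d^4)$. The last assertion of the theorem
follows from $\nu=O(m^2d)$.
\end{proof}

\section{The Idempotent Case}

Let $P$ be an $m\times m$ matrix over $R$ of degree at most $d$ with
$P^2=P$. Its image is free by the Quillen--Suslin theorem (see
\cite{q,la}), and Almeida, Blaum, D'Alfonso and Solern\'o \cite{abds}
construct a basis of degree $(md)^{O(n)}$. Combining the family
\eqref{family} and Lemma~\ref{partition} with Quillen's patching
argument \cite{q} removes the exponential.

\begin{theorem}
\label{idem}
The image of $P$ has a basis consisting of vectors of degree
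$O(\nu^2m^5d^3)$. In particular, it has a basis of degree $O(m^9d^5)$
in any number of variables.
\end{theorem}

\begin{proof}
Let $\rho\ge1$ be the rank of $P$. Projective modules of rank one over
the factorial ring $R$ are free, so $\wedge^\rho P=\eta\theta$ for a
column $\eta$ and a row $\theta$ with $\theta\eta=1$. Both have degree
at most $\rho d$. This settles the case $\rho=1$, so put
$i=\rho-1\ge1$. If $\wedge^iP$ is constant, then $P$ and $P(0)$ have
the same image over $k(x)$, hence over $R$, and there is a constant
basis. We may therefore assume $d_i>0$.

Form $H$, $a_i$, $b_i$ and $F$ from $M=P$ as in Section 2, and let
$Q=\Res(a_i,b_i)$. Then $\deg_xQ\le\Delta=4\delta^2$. We claim that
$v(Q)\le0$ for all $v$. Let $\sigma$ be a root of $a_i$. The image of
$H(\sigma)$ has dimension $\rho$. Choose a basis of it which forms an
$m\times\rho$ matrix $B$ over the valuation ring of $k(x,\sigma)$, with
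$\bar B$ of rank $\rho$. If $Z^T$ consists of the first $i$ rows of
$g'$, then
\[
F(\sigma)B=Z^TH(\sigma)B=Z^TB.
\]
By Lemma~\ref{avoid} applied to $B^T$, this matrix has a maximal minor
of value $0$. The Cauchy--Binet formula shows that $F(\sigma)$ has a
maximal minor of value at most $0$, and the claim follows from
Lemma~\ref{resultant}.

Now let $r$ be a nonzero specialization of $Q$, and let $E$ be the
image of $H$ over $R_r[s]$. There are $p,q\in\cF_1$ with
$a_iq-b_ip=1$. Write $a_i=\det(FX)$ and $b_i=\det(FX')$, where $X$ and
$X'$ consist of columns of $g$, and put
\[
U=H\big(qX\,\mathrm{adj}(FX)-pX'\,\mathrm{adj}(FX')\big).
\]
Since $FH=F$, we have $FU=I$. So the columns $u_1,\dots,u_i$ of $U$ are
a basis of a summand of $E$ with complement $E'=E\cap\ker F$. The map
$w\mapsto u_1\wedge\dots\wedge u_i\wedge w$ is an isomorphism from $E'$
to $\wedge^\rho E$, which is free on $\eta(h(s))$. Let $u_\rho\in E'$
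correspond to this generator. Up to sign, $u_\rho$ is the contraction
of $\eta(h(s))$ with the rows of $F$.

Let $\Phi$ have columns $u_1,\dots,u_\rho$, and let $\Psi$ be $F$ with
the extra row
\[
w\longmapsto\theta(h(s))(u_1\wedge\dots\wedge u_i\wedge w).
\]
The columns of $\Phi$ are a basis of $E$, and $\Psi\Phi=I$ and
$\Psi H=\Psi$. Hence $\Phi\Psi=H$. The formulas above show that $\Phi$
and $\Psi$ have entries in $\cF_t$, where $t=O(m)$ does not depend on
$r$.

Apply Lemma~\ref{partition} with $L=0$ and $N=2t$, so that
$\deg y_j\le Y=2\nu t\Delta$. Using the matrices $\Phi$ and $\Psi$
belonging to $r_j$, put
\[
\Theta_j=\Phi(y_{j-1})\Psi(y_j)
=H(y_j)+\big(\Phi(y_{j-1})-\Phi(y_j)\big)\Psi(y_j).
\]
Since $r_j^{2t}$ divides $y_{j-1}-y_j$, this matrix has entries in $R$.
Its degree is at most $4t(\Delta+\delta Y)=O(\nu m^5d^3)$. Likewise
$\Theta_j'=\Phi(y_j)\Psi(y_{j-1})$ has entries in $R$, and
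\[
\Theta_j\Theta_j'=H(y_{j-1}),\qquad\Theta_j'\Theta_j=H(y_j).
\]
Thus $\Theta_j$ maps the image of $H(y_j)$ isomorphically onto that of
$H(y_{j-1})$. The product $\Theta_1\cdots\Theta_\mu$ therefore carries
a constant basis of the image of $P(0)$ to a basis of the image of $P$
of the required degree.
\end{proof}

For example, let $f$ be a row and $u$ a column, both of degree at most
$d$, with $fu=1$. Theorem~\ref{idem} for $P=I-uf$ gives a basis of the
syzygies on $f$ whose degree is polynomial in $m$ and $d$. So once a
B\'ezout identity is given, completing a unimodular row has only a
polynomial cost in degree.

\section{Final Remarks}

For fixed $m$ and $n$, Theorem~\ref{main} gives length $O(d)$. The
following example shows that this order cannot be lowered. It is a
quantitative form of van der Kallen's argument \cite{vdk}, which
detects length by means of $K_2$.

\begin{example}
\label{lower}
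Let $k$ have characteristic zero and contain elements
$z_1,\dots,z_{2q}$ that are algebraically independent over
$\mathbb{Q}$. Write $s=x_1$ and consider
\begin{equation}
\label{word}
A=e_{12}(sz_1)e_{21}(sz_2)\cdots e_{12}(sz_{2q-1})e_{21}(sz_{2q})
\in\SL_m(R),
\end{equation}
which has degree $2q$. We claim that every factorization of $A$, of
whatever degree, has length $N\ge q$. Setting the other variables equal
to zero, we may assume that $R=k[s]$.

For any commutative ring $S$, the rule
\[
(B,\omega)(B',\omega')=
\big(BB',\ \omega+\omega'+\mathrm{tr}(B^{-1}dB\wedge dB'\,B'^{-1})\big)
\]
makes $\GL(S)\times\Omega^2_{S/\mathbb{Z}}$ into a group. The trace term
vanishes when $B$ and $B'$ are upper unitriangular for a common
ordering of the indices. Hence the elements $(e_{ij}(c),0)$ satisfy the
Steinberg relations. To a word $w$ in elementary matrices we attach the
second component $\beta(w)$ of the corresponding product. It is natural
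in $S$ and depends only on the class of $w$ in the Steinberg group. If
the letters of $w$ have entries $c_1,\dots,c_N$, then $\beta(w)$ is an
$S$-linear combination of the forms $dc_i\wedge dc_j$.

Two words for $A$ differ by an element of $K_2(k[s])$, and this group
equals $K_2(k)$ by \cite[\S6]{q2}. It follows that
\[
\omega=\beta(w)|_{s=1}-\beta(w)|_{s=0}\in\Omega^2_{k/\mathbb{Z}}
\]
is the same for all words $w$ representing $A$. A word of length $N$
shows that the alternating tensor $\omega$ has rank at most $2N$.

The word \eqref{word} gives $\omega=\sum_{i<j}c_{ij}(z)\,dz_i\wedge dz_j$,
where $c_{ij}$ is an integer polynomial with constant term $1$ if $i+j$
is odd and $0$ otherwise. List the odd indices first. The alternating
matrix of constant terms is then
$\left[\begin{smallmatrix}0&B\\-B^T&0\end{smallmatrix}\right]$, where
$B_{ij}=1$ for $i\le j$ and $B_{ij}=-1$ for $i>j$. Since
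$\det B=2^{q-1}$ and the $dz_i$ are linearly independent, $\omega$ has
rank $2q$. Thus $N\ge q$.
\end{example}

So over $\mathbb{R}$ or $\mathbb{C}$, for fixed $m\ge3$ and $n\ge1$,
the number of elementary matrices needed in degree $d$ has order
exactly $d$.

Several questions remain. When $n$ is unrestricted, we have placed the
worst length for fixed $m$ between orders $d$ and $d^2$, and we do not
know the true order. We also make no claim that the powers of $m$, or
the powers of $d$ in the degree bounds, are optimal. Finally, we used
that $k$ is infinite in order to choose $\xi$ and the specializations
in Lemma~\ref{partition}. It would be good to know whether
Theorems~\ref{main} and~\ref{idem} hold over finite fields.

\end{document}
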